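\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathrm H}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dz}{\,\mathrm d\zeta}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\qqq}{\mathfrak q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Schauder theory for the complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
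\subjclass[2020]{32W20, 35J96, 35B65}
\keywords{Complex Monge--Amp\`ere equation, Schauder estimates, Nonuniform ellipticity}

\begin{document}

\begin{abstract}
On compact Hermitian manifolds, solutions to the complex Monge--Amp\`ere equation with positive $\alpha$-H\"older density are of class $C^{2,\alpha}$. The same is true of local solutions, under a sharp condition on their second differences.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

This paper proves Schauder estimates for the complex Monge--Amp\`ere equation, and with them the Calabi--Yau theorem in its natural H\"older setting. The model case is
\begin{equation}\label{ma}
(\omega+\ddb u)^n=e^F\omega^n,\qquad \omega+\ddb u\ge0,\qquad \sup_Xu=0,
\end{equation}
on a compact, connected Hermitian manifold $(X,\omega)$ of complex dimension $n\ge2$. About the datum we only assume
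\begin{equation}\label{holder}
F\in C^{0,\alpha}(X),\qquad \alpha\in(0,1),
\end{equation}
and the question is whether $u\in C^{2,\alpha}(X)$. If $h$ is the matrix of $\omega+\ddb u$ in a chart, the coefficients of the linearized equation form the matrix $h^{-1}$. Since $\det h\approx1$, the ellipticity ratio obeys
\begin{equation}\label{ratio}
\mathcal R(h):=\frac{\text{highest eigenvalue of }h}{\text{lowest eigenvalue of }h}\lesssim(\tr h)^n,
\end{equation}
and the exponent cannot be lowered. Thus \eqref{ma} is nonuniformly elliptic, with a ratio growing polynomially in the Laplacian of the solution.

For smooth $F$, equation \eqref{ma} was solved by Yau \cite{Yau} in the K\"ahler case and by Tosatti \& Weinkove \cite{TW} in general, up to adding a constant to $F$. The ratio \eqref{ratio} is controlled by the Laplacian estimate of Aubin and Yau \cite{Aub,Yau}, a Bernstein type argument that differentiates $F$ twice. On K\"ahler manifolds Chen \& He \cite{CH} lowered the requirement to $F\in W^{1,p}$ with $p>2n$, which is still one full derivative. When $F$ has no derivatives, pluripotential theory gives continuous, and in fact H\"older continuous, solutions \cite{Ko98,Ko08,KN15,KN19}. For bounded densities on K\"ahler manifolds, every exponent below $2/(n+1)$ is reached in \cite{DDG}.

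For the real Monge--Amp\`ere equation, Schauder theory is due to Caffarelli \cite{Caf}. His proof is perturbative and relies on the geometry of convex sections, which has no known counterpart for plurisubharmonic functions. Moreover, the local equation
\begin{equation}\label{maloc}
\det(u_{j\bar k})=e^F\qquad\text{in }\Omega\subset\C^n
\end{equation}
has singular solutions even when $F$ is analytic. B\l ocki's version \cite{Bl99} of Pogorelov's example is
\begin{equation}\label{example}
u_0(z_1,z')=(1+|z_1|^2)|z'|^{2-2/n},\qquad e^{F}=(1-1/n)^n(1+|z_1|^2)^{n-2}.
\end{equation}
The available results under \eqref{holder} are conditional. Solutions are known to be $C^{2,\alpha}$ if they are already $C^{1,1}$, by Dinew, Zhang \& Zhang \cite{DZZ}, or have bounded Laplacian, by Wang \cite{Wang} (see also \cite{TWWY,Chu}), or are $C^{1,\beta}$ with $\beta$ close to one in terms of $n$ and $\alpha$, by Li, Li \& Zhang \cite{LLZ}. Small perturbations of smooth solutions are treated by Cheng \& Xu \cite{CX}. To the best of our knowledge, the unconditional statement has remained open, already on flat tori.

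A similar obstruction arises for nonuniformly elliptic variational integrals, where De Filippis \& Mingione overcame it in \cite{DM1,DM2}; see also \cite{DDH}. They regard H\"older continuity of the data as fractional differentiability of the equation, and carry out Bernstein's method with finite differences. This bounds the quantity on which the ellipticity ratio depends, and perturbation arguments are used only afterwards. We apply this idea to the Aubin--Yau estimate.

\subsection{Results}
Throughout, $n\ge2$ and $\alpha\in(0,1)$. A modulus of continuity is a continuous, concave, non-decreasing function $\mu\colon[0,\infty)\to[0,\infty)$ with $\mu(0)=0$. Further notation is in Section \ref{secnot}.

\begin{definition}
A weak solution to \eqref{ma} is a continuous $\omega$-plurisubharmonic function satisfying \eqref{ma} in the sense of Bedford \& Taylor \cite{BT,KN15}. Weak solutions to \eqref{maloc} are continuous plurisubharmonic functions satisfying \eqref{maloc} in the same sense.
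\end{definition}

\begin{theorem}\label{t1}
Let $u$ be a weak solution to \eqref{ma}, where $F$ has modulus of continuity $\mu$.
\begin{itemize}
\item (Continuous densities) For every $\beta\in(0,1)$ we have
\begin{equation}\label{m1}
\|u\|_{C^{1,\beta}(X)}\le c\equiv c(X,\omega,\|F\|_{L^\infty},\mu,\beta).
\end{equation}
\item (Laplacian bound) If $\int_0^1\sqrt{\mu(\rr)}\dd\rr/\rr<\infty$, then
\begin{equation}\label{m2}
c^{-1}\omega\le\omega+\ddb u\le c\,\omega,\qquad c\equiv c(X,\omega,\|F\|_{L^\infty},\mu).
\end{equation}
\item (Schauder) If \eqref{holder} holds, then $u\in C^{2,\alpha}(X)$ and
\begin{equation}\label{m3}
\|u\|_{C^{2,\alpha}(X)}\le c\equiv c(X,\omega,\alpha,\|F\|_{C^{0,\alpha}}).
\end{equation}
\end{itemize}
\end{theorem}

Together with existence and uniqueness of weak solutions \cite{Ko98,Ko03}, this gives

\begin{corollary}
Let $(X,\omega)$ be a compact, connected K\"ahler manifold. Every positive $C^{0,\alpha}$ volume form of total mass $\int_X\omega^n$ is the volume form of exactly one $C^{0,\alpha}$ K\"ahler metric $\omega+\ddb u$.
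\end{corollary}

The method tolerates degenerate cohomology classes and densities with zeros and poles. Let $(X,\omega)$ be K\"ahler and let $\vartheta\ge0$ be a smooth closed $(1,1)$-form. Assume that $e^F\in L^p(X)$ for some $p>1$ and that $\int_Xe^F\omega^n=\int_X\vartheta^n>0$. By Eyssidieux, Guedj \& Zeriahi \cite{EGZ} there is a unique bounded $\vartheta$-plurisubharmonic solution to
\begin{equation}\label{masing}
(\vartheta+\ddb u)^n=e^F\omega^n,\qquad\sup_Xu=0.
\end{equation}

\begin{theorem}\label{t2}
In this setting, let $S\subsetneq X$ be an analytic set containing the non-K\"ahler locus of the class of $\vartheta$, and let $d:=\min\{1,\dist(\cdot,S)\}$. Assume that, for some $L\ge1$,
\begin{equation}\label{poly}
e^{|F(x)|}+[F]_{0,\alpha;B(x,d(x)/2)}\le L\,d(x)^{-L}\qquad\text{for all }x\in X\setminus S,
\end{equation}
where $B(x,\rr)$ is the geodesic ball. Then the solution to \eqref{masing} belongs to $C^{2,\alpha}_{\rm loc}(X\setminus S)$.
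\end{theorem}

Condition \eqref{poly} covers a positive H\"older function multiplied by powers of norms of holomorphic sections whose zeros lie in $S$. These are the densities arising on resolutions of log terminal varieties. For densities that are smooth off $S$, see \cite{EGZ,Pau,DNL}.

\subsection{A road map to the proofs}
We describe the a priori estimates, taking for simplicity $h=(v_{j\bar k})$ with $v$ smooth and $\log\det h=F$.
\begin{itemize}
\item A finite difference Laplacian. As in \cite{DM2}, derivatives are replaced by second differences. We use their average
\[
w(x,r):=\fint_{B_r(x)}v\dd y-v(x).
\]
The use of $w/r^2$ in place of $\Delta v$ goes back to \cite{BT} and is central in \cite{BD}. At a fixed scale it produces an error of size $r^{\alpha-2}$, which is why second derivatives of the density are needed there. We treat $r$ as an additional variable, and touch $w$ from above by a multiple of $r^{2-\eps}e^{-b(x)}$, where $b$ is a weight. Perturbing the critical power in this way is in the spirit of Ishii \& Lions \cite{IL}.

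\item A fractional Bernstein inequality. This is Proposition \ref{key}, the main new ingredient. Maximality in $x$ forces near equality in Jensen's inequality for $\log\det$. Hence $h$ is nearly constant on $B_r(x)$, with relative error $(\osc_{B_r(x)}F)^{1/2}$. Maximality in $r$ says that the averages of $\tr h$ decrease at relative rate $\eps$. The two facts are compatible only if
\begin{equation}\label{heur}
\eps\le c(n)\big(\osc_{B_r(x)}F\big)^{1/2}.
\end{equation}
Inequality \eqref{heur} plays the role of the renormalized Caccioppoli inequality of \cite{DM2}. Here we renormalize $h$ by its own average, and the ellipticity ratio disappears from the constants. Under \eqref{holder} the losses in \eqref{heur} are summable over dyadic scales.

\item Removing the gradient of the weight. Differentiating $e^{-b}$ twice creates a term that is quadratic in $Db$ and has the wrong sign. We cancel it by letting the radius vary as the modulus of a holomorphic function of $x$. This uses the plurisubharmonic dependence of means on centre and radius, a device of Kiselman and Demailly \cite{Kis,Dem94} that was applied to H\"older estimates in \cite{DDG}.

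\item Globalization. In Proposition \ref{apriori} the Euclidean quantities $w$ of different charts are glued by taking a weighted maximum, as in \cite{Dem92}. The weight is that of Aubin and Yau, with a convex correction for the torsion as in Phong \& Sturm \cite{PS}, and with Tsuji's barrier \cite{Tsu}. Once the Laplacian is bounded, the conditional theory of Section \ref{seccond} applies.
\end{itemize}

\subsection{Local solutions}
In view of \eqref{example}, solutions to \eqref{maloc} can be regular only under an additional assumption. We determine the sharp one in the scale of Nikol'skii spaces.

\begin{theorem}[Sharp local threshold]\label{t3}
Let $u\in C^0(\overline B_3)$ be a weak solution to \eqref{maloc} in $B_3$, with $F\in C^{0,\alpha}(\overline B_3)$. Assume that
\begin{equation}\label{nik}
\|u(\cdot+y)+u(\cdot-y)-2u\|_{L^p(B_2)}\le M|y|^s\qquad\text{for }|y|\le1,
\end{equation}
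where $p\in[1,\infty]$ and
\begin{equation}\label{gap}
2-\frac2n+\frac{2(n-1)}p<s\le2.
\end{equation}
Then $\|u\|_{C^{2,\alpha}(B_{1/4})}\le c$, where $c$ depends only on $n,\alpha,p,s,M,\|u\|_{L^\infty}$ and $\|F\|_{C^{0,\alpha}}$.
\end{theorem}

After rescaling, the cases $p=\infty$ and $s=2$ read as follows.

\begin{corollary}\label{c2}
Let $u$ be a weak solution to \eqref{maloc} with $F\in C^{0,\alpha}_{\rm loc}(\Omega)$. If $u\in C^{1,\beta}_{\rm loc}(\Omega)$ with $\beta>1-2/n$, or if $u\in W^{2,p}_{\rm loc}(\Omega)$ with $p>n(n-1)$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.
\end{corollary}

The first criterion is the complex analogue of a theorem of Urbas \cite{Urb}. It replaces the threshold of \cite{LLZ} by the optimal one, which does not depend on $\alpha$. The second extends the theorem of B\l ocki \& Dinew \cite{BD} from $C^{1,1}$ densities to H\"older ones. Theorem \ref{t3} fails when the first inequality in \eqref{gap} becomes an equality; see Remark \ref{sharp}.

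\section{Preliminaries}

\subsection{Notation}\label{secnot}
The letter $c$ stands for a constant larger than one that may change from line to line. We write $B_r(x)$ for Euclidean balls in $\C^n$, and set $B_r:=B_r(0)$ and $\BB:=B_1$. The average of $f$ on $E$ is $(f)_E=\fint_Ef$, and $[f]_{0,\alpha;E}$ is the H\"older seminorm. Finite differences are $\tau_yf:=f(\cdot+y)-f$.

Points of $\C^n$ are column vectors and $^*$ is the conjugate transpose. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. For a real function $v$ we let $\partial v$ be the row vector $(\partial_{z_k}v)_k$, and $\HH v:=(\partial_{\bar z_j}\partial_{z_k}v)_{jk}$. Then $\tr\HH v=\Delta v/4$, and
\begin{equation}\label{chain}
\HH(e^v)=e^v(\HH v+\partial v^*\partial v),\qquad \HH(v\circ\Xi)=J^*(\HH v\circ\Xi)J
\end{equation}
whenever $\Xi$ is holomorphic with Jacobian matrix $J$. In a chart, real $(1,1)$-forms are identified with Hermitian matrices, in such a way that $\ddb v$ corresponds to $\HH v$.

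\subsection{Ball means}
Given $v$, we set $T:=\tr\HH v$ and
\begin{equation}\label{defw}
w(x,r):=\fint_\BB v(x+r\zeta)\dz-v(x),\qquad m(x,r):=\fint_\BB(1-|\zeta|^2)T(x+r\zeta)\dz.
\end{equation}
We also need the kernel
\begin{equation}\label{defk}
k(\zeta):=(n+1)|\zeta|^2-n=1-(n+1)(1-|\zeta|^2),\qquad\int_\BB k\dz=0.
\end{equation}

\begin{lemma}\label{means}
If $v$ is smooth near $\overline B_r(x)$, then
\begin{equation}\label{ident}
r\partial_rw=2r^2m,\qquad r\partial_rm=2\fint_\BB k(\zeta)T(x+r\zeta)\dz,\qquad \frac{w}{r^2}=2\int_0^1t\,m(x,tr)\dd t.
\end{equation}
In particular $w/r^2$ is smooth up to $r=0$, where it equals $T(x)/(n+1)$. If $T\ge0$, then
\begin{equation}\label{lower}
r^2(T)_{B_{r/4}(x)}\le c(n)\,w(x,r).
\end{equation}
\end{lemma}

\begin{proof}
We have $r\partial_rw=r\fint_\BB Dv(x+r\zeta)\cdot\zeta\dz$. Writing $\zeta=-\frac12D(1-|\zeta|^2)$ and integrating by parts gives the first identity. The third follows by integration in $r$. For the second, differentiate
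\[
m(x,r)=\frac1{|\BB|r^{2n}}\int_{B_r(x)}\Big(1-\frac{|y-x|^2}{r^2}\Big)T(y)\dd y.
\]
Finally, if $T\ge0$ then $(T)_{B_{r/4}(x)}\le c\,m(x,tr)$ for $1/2\le t\le1$, and \eqref{lower} follows.
\end{proof}

\subsection{Existence and uniqueness}\label{secfacts}
We use the following known results.
\begin{itemize}
\item[(E1)] If $F\in C^\infty(X)$, there is a constant $\mathfrak c$, with $|\mathfrak c|\le\|F\|_{L^\infty}$, such that \eqref{ma} with datum $F+\mathfrak c$ has a smooth solution $u$ with $\omega+\ddb u>0$. Moreover $\|u\|_{L^\infty}\le c(X,\omega,\|F\|_{L^\infty})$. See \cite{Yau,TW,Bl11}.
\item[(E2)] If $F\in C^0(X)$, there is exactly one pair $(\mathfrak c,u)$ such that $u$ is a weak solution to \eqref{ma} with datum $F+\mathfrak c$. See \cite{KN15,Ng,KN19}, and \cite{Ko98,Ko03} for the K\"ahler case.
\item[(E3)] On a ball, the Dirichlet problem for \eqref{maloc} with smooth $F$ and smooth boundary values has a strictly plurisubharmonic solution that is smooth up to the boundary \cite{CKNS}. By the comparison principle \cite{BT}, uniform convergence of $F$ and of the boundary values implies uniform convergence of the corresponding weak solutions.
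\item[(E4)] Monge--Amp\`ere measures converge weakly when the potentials converge locally uniformly, and those of bounded potentials do not charge proper analytic sets \cite{BT,BT2,KN15}. By mollification, a weak solution with locally bounded Laplacian solves the equation almost everywhere.
\end{itemize}

\section{Conditional Schauder estimates}\label{seccond}

The next result is essentially contained in \cite{Wang,TWWY,Chu}. We recall the argument in order to have the precise form needed later.

\begin{proposition}\label{cond}
Let $g$ be a smooth field of Hermitian matrices on $\overline B_2$. Let $u$ be continuous, with $h:=g+\HH u\ge0$ and
\[
\|u\|_{L^\infty(B_2)}+\|\Delta u\|_{L^\infty(B_2)}+\|F\|_{C^{0,\alpha}(B_2)}+\|g\|_{C^2(B_2)}\le M.
\]
If $\det h=e^F$ almost everywhere, then $\|u\|_{C^{2,\alpha}(B_1)}\le c(n,\alpha,M)$.
\end{proposition}

\begin{proof}
The bounds on trace and determinant give $L^{-1}I\le h\le LI$ with $L\equiv L(n,M)$. For Hermitian $Y$ set
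\[
\mathcal G(Y):=\min\{\tr(PY)-\log\det P-n\colon L^{-1}I\le P\le LI\},
\]
so that $\mathcal G(h)=\log\det h$. The operator $\mathcal G(g(x)+\HH u)$ is concave and uniformly elliptic in $D^2u$, and it is Lipschitz in $x$ uniformly in $D^2u$. Since $u\in W^{2,q}_{\rm loc}$ for every $q<\infty$, it solves $\mathcal G(g+\HH u)=F$ in the viscosity sense \cite{Lio}. The theorems of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} then bound $u$ in $C^{2,\gamma}(B_{7/4})$ for some $\gamma\equiv\gamma(n,\alpha,M)\in(0,\alpha)$.

To reach the exponent $\alpha$, note that for $|y|\le1/8$
\[
\tr(P_y\HH\tau_yu)=\tau_yF-\tr(P_y\tau_yg),\qquad P_y:=\int_0^1(h+t\tau_yh)^{-1}\dd t.
\]
On $B_{3/2}$ the coefficients $P_y$ are uniformly elliptic and bounded in $C^{0,\gamma}$. The right-hand side has $C^{0,\gamma}$-norm at most $c|y|^{\alpha-\gamma}$, and $|\tau_yu|\le c|y|$. Linear Schauder theory gives $[\tau_yD^2u]_{0,\gamma;B_{11/8}}\le c|y|^{\alpha-\gamma}$, hence $|\tau_y\tau_yD^2u|\le c|y|^\alpha$ on $B_{5/4}$. As $\alpha<1$, this bounds $D^2u$ in $C^{0,\alpha}(B_1)$.
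\end{proof}

\section{A fractional (renormalized) Bernstein inequality}

In this section all constants depend only on $n$.

\subsection{Near equality in Jensen's inequality}

\begin{lemma}\label{jensen}
Let $h$ be a continuous field of positive definite Hermitian matrices on $\overline\BB$, and let $a$ be a row vector. Set $J(\zeta):=I+\zeta a$ and
\[
A:=\fint_\BB J^*hJ\dz,\qquad\mathcal T:=(\tr h)_\BB,\qquad\mathcal L:=(\log\det h)_\BB.
\]
Then
\begin{equation}\label{j1}
A\ge c^{-1}e^{\mathcal L}\,\mathcal T^{1-n}I.
\end{equation}
Moreover, there is $\sigma_*\equiv\sigma_*(n)\in(0,1]$ with the following property. If
\begin{equation}\label{j2}
\log\det A\le\mathcal L+\sigma^2\quad\text{for some }\sigma\in[0,\sigma_*],\qquad\text{and}\qquad\fint_\BB k\tr h\dz\le0,
\end{equation}
then
\begin{equation}\label{j3}
\mathcal T\le4\tr A\qquad\text{and}\qquad\fint_\BB k\tr h\dz\ge-c\,\sigma\,\mathcal T.
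\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Renormalization.} Since $\det J=1+a\zeta\ne0$ almost everywhere, $A$ is positive definite. Set $Q:=A^{-1/2}J^*hJA^{-1/2}$, so that $(Q)_\BB=I$. Averaging $\log\det Q=\log\det h+\log|1+a\zeta|^2-\log\det A$ gives
\begin{equation}\label{defect}
\log\det A-\mathcal L=\fint_\BB(\tr Q-n-\log\det Q)\dz+\iota(|a|).
\end{equation}
Here, by Jensen's formula on circles and unitary invariance,
\[
\iota(|a|):=\fint_\BB\log|1+a\zeta|^2\dz=2\fint_\BB\log^+(|a||\zeta_1|)\dz.
\]
Both terms on the right of \eqref{defect} are non-negative. The function $\iota$ is non-decreasing, it is positive on $(1,\infty)$, and $e^{\iota(t)}\ge(1+t)^2/c$.

If $a\xi=0$ then $J\xi=\xi$, and so $\xi^*A\xi\le\mathcal T|\xi|^2$. Hence the $n-1$ lowest eigenvalues of $A$ are at most $\mathcal T$. The highest one is at most $(1+|a|)^2\mathcal T$. Since \eqref{defect} gives $\det A\ge(1+|a|)^2e^{\mathcal L}/c$, we obtain \eqref{j1}.

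From now on assume \eqref{j2}. Let $t_1,\dots,t_n$ be the eigenvalues of $Q$. By \eqref{defect} and the inequality $(\sqrt t-1)^2\le t-1-\log t$, we have $\fint_\BB\sum_l(\sqrt{t_l}-1)^2\dz\le\sigma^2$. Also $\fint_\BB\sum_l(\sqrt{t_l}+1)^2\dz\le4n$. The Cauchy--Schwarz inequality and \eqref{defect} yield
\begin{equation}\label{close}
\fint_\BB\|Q-I\|\dz\le2\sqrt n\,\sigma,\qquad\iota(|a|)\le\sigma^2.
\end{equation}

\emph{Step 2: Comparison with a holomorphic field.} Let $\rr\le1$ be such that $\rr|a|<1$. On $B_\rr$ we have $h=G^*QG$, where
\[
G:=A^{1/2}J^{-1}=\sum_{j\ge0}(-1)^jA^{1/2}(\zeta a)^j,\qquad|G|^2\le\frac{\tr A}{(1-\rr|a|)^2}.
\]
In particular $\big|\tr h-|G|^2\big|\le\|Q-I\||G|^2$. The terms of the series are homogeneous holomorphic polynomials of different degrees, so they are orthogonal on spheres. The mean of $|G|^2$ on $\{|\zeta|=t\}$ is therefore $\sum_j\gamma_jt^{2j}$, with
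\[
\gamma_j\ge0,\qquad\gamma_0=\tr A,\qquad\gamma_1=\frac{|a|^2}n\tr A.
\]
Set $I_j(\rr):=\int_{B_\rr}k|\zeta|^{2j}\dz$. By \eqref{defk},
\[
(n+1)I_{j+1}(\rr)-nI_j(\rr)=\int_{B_\rr}k^2|\zeta|^{2j}\dz>0.
\]
Thus $I_1(1)>I_0(1)=0$, and $I_1(\rr)\ge0$ implies $I_j(\rr)\ge0$ for all $j\ge1$. Using \eqref{close}, we conclude that if $I_1(\rr)\ge0$ then
\begin{equation}\label{moment}
\int_{B_\rr}k\tr h\dz\ge\Big[I_0(\rr)+\frac{|a|^2}nI_1(\rr)-\frac{c\,\sigma}{(1-\rr|a|)^2}\Big]\tr A.
\end{equation}

\emph{Step 3: Conclusion.} Fix $\rr_*\equiv\rr_*(n)<1$ so close to one that
\[
k\ge0\ \text{ on }\BB\setminus B_{\rr_*},\qquad I_1(\rr_*)>0,\qquad I_0(\rr_*)+\frac{I_1(\rr_*)}{4n}>0.
\]
Fix $a_*\in(1,1/\rr_*)$ and require $\sigma_*^2<\iota(a_*)$. Then \eqref{close} gives $|a|<a_*$. Suppose that $|a|\ge1/2$. If $\sigma_*$ is small enough in terms of $n$, then \eqref{moment} with $\rr=\rr_*$ gives
\[
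\int_\BB k\tr h\dz\ge\int_{B_{\rr_*}}k\tr h\dz>0,
\]
contradicting \eqref{j2}. Hence $|a|<1/2$. It follows that $I/4\le JJ^*\le9I/4$ on $\BB$, and so $\mathcal T/4\le\tr A\le9\mathcal T/4$. This and \eqref{moment} with $\rr=1$ prove \eqref{j3}.
\end{proof}

\subsection{Contact points}

\begin{proposition}\label{key}
Let $v$ be a real function and $\theta$ a field of trace-free Hermitian matrices, both smooth near $\overline B_r(x_0)$, with $h:=\HH v+\theta>0$. Let $\Theta\ge\|\theta\|_{C^2(B_r(x_0))}$ and let $w$ be as in \eqref{defw}. Assume that, for some $\lambda>0$, $\eps\in[0,1]$ and some function $b$ of class $C^2$ near $x_0$,
\begin{equation}\label{touch}
(x,\rr)\mapsto w(x,\rr)-\lambda\rr^{2-\eps}e^{-b(x)}\quad\text{has a local maximum at }(x_0,r).
\end{equation}
Set $W:=\lambda r^{-\eps}e^{-b(x_0)}$ and $\mathcal L:=(\log\det h)_{B_r(x_0)}$. Then
\begin{equation}\label{k1}
r^2W\le r\partial_rw(x_0,r),\qquad W/2\le(\tr h)_{B_r(x_0)}\le(n+1)W,
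\end{equation}
and there is a Hermitian matrix $A$ such that
\begin{equation}\label{k2}
c^{-1}e^{\mathcal L}W^{1-n}I\le A\le\Big[h-r^2W\,\HH b+c\,\Theta r^2(I+\partial b^*\partial b)\Big](x_0).
\end{equation}
Moreover, there is $c_*\equiv c_*(n)\ge1$ such that, for every $\sigma\in[0,\sigma_*]$,
\begin{equation}\label{k3}
\log\det A\le\mathcal L+\sigma^2\quad\Longrightarrow\quad\eps\le c_*\sigma\quad\text{and}\quad W\le8\tr A.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Varying the radius.} As $\theta$ is trace-free, $T=\tr h>0$. Write $m:=m(x_0,r)$ and $\mathcal K:=\fint_\BB k(\zeta)T(x_0+r\zeta)\dz$. By \eqref{ident}, the first and second order conditions for \eqref{touch} in the variable $\log\rr$ are
\[
2m=(2-\eps)W,\qquad4m+4\mathcal K\le(2-\eps)^2W.
\]
Therefore $W/2\le m\le W$ and
\begin{equation}\label{decay}
\mathcal K\le-\eps m/2\le-\eps W/4\le0.
\end{equation}
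By \eqref{defk} we have $m\le(T)_{B_r(x_0)}=\mathcal K+(n+1)m$. Since $r\partial_rw=2r^2m$, this proves \eqref{k1}.

\emph{Step 2: Varying centre and radius together.} Define
\[
\ell(x):=\frac2{2-\eps}\,\partial b(x_0)(x-x_0),\qquad\rr(x):=r|e^{\ell(x)}|,\qquad a:=\frac{2r}{2-\eps}\,\partial b(x_0).
\]
Then $\lambda\rr(x)^{2-\eps}e^{-b(x)}=r^2We^{f(x)}$, where $f:=(2-\eps)\operatorname{Re}\ell-b+b(x_0)$. At $x_0$ we have $f=0$, $\partial f=0$ and $\HH f=-\HH b$. Since $\BB$ is invariant under multiplication by unit complex numbers,
\[
w(x,\rr(x))=\fint_\BB v\big(x+re^{\ell(x)}\zeta\big)\dz-v(x).
\]
For fixed $\zeta$, the map $x\mapsto x+re^{\ell(x)}\zeta$ is holomorphic, with Jacobian $J=I+\zeta a$ at $x_0$. By \eqref{touch}, the function $w(x,\rr(x))-r^2We^{f(x)}$ has a local maximum at $x_0$. Hence \eqref{chain} gives
\[
\fint_\BB J^*\,\HH v(x_0+r\zeta)\,J\dz\le\HH v(x_0)-r^2W\,\HH b(x_0).
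\]
Set
\[
A:=\fint_\BB J^*h(x_0+r\zeta)J\dz,\qquad E:=\fint_\BB J^*\theta(x_0+r\zeta)J\dz-\theta(x_0).
\]
We have shown that $A\le h(x_0)-r^2W\,\HH b(x_0)+E$. As $J\xi=\xi+(a\xi)\zeta$,
\begin{align*}
\xi^*E\xi&=\xi^*\big[(\theta)_{B_r(x_0)}-\theta(x_0)\big]\xi+2\operatorname{Re}\Big[(a\xi)\fint_\BB\xi^*\theta(x_0+r\zeta)\zeta\dz\Big]\\
&\qquad+|a\xi|^2\fint_\BB\zeta^*\theta(x_0+r\zeta)\zeta\dz\\
&\le c\,\Theta\big(r^2|\xi|^2+r|\xi||a\xi|+|a\xi|^2\big),
\end{align*}
where we used Taylor's formula and $(\zeta)_\BB=0$. Since $|a\xi|\le2r|\partial b(x_0)\xi|$, the upper bound in \eqref{k2} follows.

\emph{Step 3: Conclusion.} Apply Lemma \ref{jensen} to $\zeta\mapsto h(x_0+r\zeta)$. The lower bound in \eqref{k2} follows from \eqref{j1} and \eqref{k1}. Under the premise of \eqref{k3}, inequality \eqref{decay} shows that \eqref{j2} holds. Then \eqref{j3}, \eqref{k1} and \eqref{decay} give $W\le8\tr A$ and $\eps W/4\le-\mathcal K\le c\,\sigma W$.
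\end{proof}

\section{Proof of Theorem \ref{t3}}

Here $c$ denotes constants depending only on the quantities listed in Theorem \ref{t3}, and $w$ is defined by \eqref{defw} with $v=u$.

\subsection{Choice of the exponents}
The first inequality in \eqref{gap} is strict, so we may assume $p<\infty$. For the same reason we can fix $\ttt\in(0,2/n)$ such that
\[
2\delta:=p(s-2+\ttt)-2(n-1)>0.
\]
We then fix $\qqq\ge1$ and $\gamma>0$ with
\begin{equation}\label{numer}
4/\qqq<\min\{\delta,2-n\ttt\},\qquad4\gamma:=\min\{\alpha,\,2-n\ttt-4/\qqq\}.
\end{equation}

\subsection{A barrier for the concentration set}
For integers $i\ge0$ let $R_i:=2^{-i}$ and
\[
E_i:=\{x\in B_1\colon w(\cdot,R_i)\ge R_i^{2-\ttt}\ \text{on }B_{R_i/8}(x)\}.
\]
Let $Y_i$ be a maximal $R_i$-separated subset of $E_i$. Averaging \eqref{nik} over $y\in B_{R_i}$ gives $\|w(\cdot,R_i)\|_{L^p(B_2)}\le MR_i^s$. The balls $B_{R_i/8}(y)$, $y\in Y_i$, are disjoint, so
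\[
\#Y_i\le cR_i^{p(s-2+\ttt)-2n}=cR_i^{2\delta-2}.
\]
For an integer $i_*\ge0$ consider the smooth plurisubharmonic function
\[
\Pi(x):=\sum_{i=0}^{i_*}R_i^{2-\delta}\sum_{y\in Y_i}\log\frac{|x-y|^2+R_i^2}5.
\]
The series $\sum_iR_i^\delta\log(5/R_i^2)$ converges. Moreover $\HH\log(|z|^2+R^2)\ge I/(4R^2)$ for $|z|\le R$, and each point of $E_i$ is within distance $R_i$ of $Y_i$. Hence
\begin{equation}\label{barrier}
-c_0\le\Pi\le0\ \text{ on }B_1,\qquad\HH\Pi\ge\tfrac14R_i^{-\delta}I\ \text{ on }E_i\ \text{ for }i\le i_*,
\end{equation}
with $c_0$ independent of $i_*$.

\subsection{The Laplacian bound}
Let $\eta(x):=1-|x|^2$. We claim that, if $\Lambda$ is large enough in terms of the data,
\begin{equation}\label{claim}
w(x,\rr)\le\Lambda e^{c_0}\rr^2\eta(x)^{-\qqq}\qquad\text{for all }x\in B_1,\ 0<\rr\le1.
\end{equation}

\emph{Step 1: A contact point.} Suppose that, at some point, the left-hand side exceeds the right-hand side by $4\nu>0$. By uniform continuity of $u$ we can choose $i_*$ such that $w(x,\rr)\le\nu$ for $\rr\le R_{i_*}$. No constant below depends on $\nu$ or $i_*$. By (E3) there is a smooth, strictly plurisubharmonic $\tilde u$ on $\overline B_3$, with associated function $\tilde w$, such that
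\begin{equation}\label{approx}
|\tilde w-w|\le\min\{\nu,R_{i_*}^2\},\qquad\|\log\det h\|_{C^{0,\alpha}(B_3)}\le c,\qquad\text{where }h:=\HH\tilde u.
\end{equation}
On $B_1\times(0,1]$ set
\[
\Psi(x,\rr):=\tilde w(x,\rr)-\Lambda\rr^2e^{-\rr^\gamma-b(x)},\qquad b:=\qqq\log\eta+\Pi.
\]
We have $\sup\Psi\ge3\nu$, while $\Psi\le2\nu$ for $\rr\le R_{i_*}$. Also $\Psi\to-\infty$ as $|x|\to1$, uniformly for $\rr\ge R_{i_*}$. So $\Psi$ attains its maximum at some $(x_0,r)$ with $r>R_{i_*}$. Put $W:=\Lambda e^{-r^\gamma-b(x_0)}$. Then
\[
e^{-1}\Lambda r^2\eta(x_0)^{-\qqq}\le r^2W\le w(x_0,r)\le2\|u\|_{L^\infty}.
\]
For large $\Lambda$ this gives
\begin{equation}\label{small}
r\le c\Lambda^{-1/2}\le1/8,\qquad\eta(x_0)^{-2}\le r^{-4/\qqq}.
\end{equation}
In particular the maximum is interior, and $r$ is as small as we wish.

Let $\eps:=\gamma r^\gamma\in(0,1)$. The function $\rr^\gamma$ is convex in $\log\rr$, so $\rr^\gamma\ge r^\gamma+\eps\log(\rr/r)$. Hence $\tilde w$ satisfies \eqref{touch} with $\lambda=\Lambda r^\eps e^{-r^\gamma}$. Proposition \ref{key} applies with $\theta=0$ and the above $W$. It provides a matrix $A$ with
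\begin{equation}\label{Aloc}
c^{-1}W^{1-n}I\le A\le h(x_0)-r^2W\,\HH b(x_0).
\end{equation}
Since $-\HH\log\eta\le2\eta^{-2}I$, by \eqref{small} we also have
\begin{equation}\label{Hb}
-\HH b(x_0)\le2\qqq\,r^{-4/\qqq}I-\HH\Pi(x_0).
\end{equation}

\emph{Step 2: Absorbing the cut-off.} We show that, for large $\Lambda$,
\begin{equation}\label{absorb}
(1-cr^{4\gamma})A\le h(x_0).
\end{equation}
Choose $i$ with $R_i/16<r\le R_i/8$, so that $0\le i\le i_*$.

If $x_0\in E_i$, then \eqref{barrier}, \eqref{Hb} and $4/\qqq<\delta$ give $\HH b(x_0)\ge0$ for small $r$. In this case \eqref{absorb} follows from \eqref{Aloc}.

If $x_0\notin E_i$, there is $y\in B_{R_i/8}(x_0)$ with $w(y,R_i)<R_i^{2-\ttt}$. By \eqref{approx}, $\tilde w(y,R_i)\le2R_i^{2-\ttt}$. Since $B_r(x_0)\subset B_{R_i/4}(y)$, inequalities \eqref{k1} and \eqref{lower} give
\[
W\le2(\tr h)_{B_r(x_0)}\le c(\tr h)_{B_{R_i/4}(y)}\le cR_i^{-2}\tilde w(y,R_i)\le cr^{-\ttt}.
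\]
Using \eqref{Hb}, $\HH\Pi\ge0$ and the lower bound in \eqref{Aloc}, we find
\[
-r^2W\,\HH b(x_0)\le cr^{2-4/\qqq}W^nA\le cr^{2-4/\qqq-n\ttt}A\le cr^{4\gamma}A.
\]
Again \eqref{absorb} follows.

\emph{Step 3: Conclusion.} By \eqref{absorb}, \eqref{approx} and $4\gamma\le\alpha$, for small $r$
\[
\log\det A\le\log\det h(x_0)+cr^{4\gamma}\le(\log\det h)_{B_r(x_0)}+cr^{4\gamma}.
\]
Now \eqref{k3} gives $\gamma r^\gamma=\eps\le cr^{2\gamma}$. For large $\Lambda$ this contradicts \eqref{small}, and \eqref{claim} is proved.

As $\rr\to0$, the functions $w(\cdot,\rr)/\rr^2$ converge to $\Delta u/(4n+4)$ in the sense of distributions. Hence $0\le\Delta u\le c$ on $B_{1/2}$. By (E4) and a rescaled form of Proposition \ref{cond} with $g=0$, Theorem \ref{t3} follows. \qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Both theorems come from one a priori estimate for smooth solutions, Proposition \ref{apriori}, followed by approximation.

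\subsection{The uniform estimate}
Fix finitely many holomorphic charts of $X$, each with image $B_5$, such that the preimages of $B_1$ cover $X$. In each chart, $g$ is the matrix of $\omega$. Fix $\kappa_0\ge1$ such that, on $\overline B_4$, Euclidean lengths and $\omega$-lengths differ by a factor at most $\kappa_0$. Set $\kappa:=2\kappa_0^2$.

Let $N\ge1$ and let $\vartheta$ be a smooth real $(1,1)$-form, not necessarily closed. Let $Z\subsetneq X$ be closed, possibly empty, and let $\chi\in C^\infty(X\setminus Z)$ satisfy
\begin{equation}\label{chi}
\chi\le0,\qquad\chi(x)\to-\infty\ \text{ as }x\to Z,\qquad\vartheta+\ddb\chi\ge\omega/N\ \text{ on }X\setminus Z.
\end{equation}
For Theorem \ref{t1} only the case $\vartheta=\omega$, $Z=\emptyset$, $\chi=0$ is needed. We consider $u,F\in C^\infty(X)$ such that
\begin{equation}\label{ass}
\begin{cases}
\ \vartheta+\ddb u>0,\quad(\vartheta+\ddb u)^n=e^F\omega^n\quad\text{on }X\\[1mm]
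\ \|u\|_{L^\infty}+\|\vartheta\|_{C^3}\le N,\qquad F\le N(1-\chi)\quad\text{on }X\setminus Z\\[1mm]
\ |F(x)-F(y)|\le\mu(\dist(x,y))\quad\text{if }x\notin Z,\ \dist(x,y)\le e^{N\chi(x)}/N,
\end{cases}
\end{equation}
where $\mu$ is a modulus of continuity. In the $i$-th chart, let $\varphi_i$ solve $\tr\HH\varphi_i=\tr\vartheta$ in $B_4$ with zero boundary values, and set
\[
v_i:=u+\varphi_i,\qquad\theta_i:=\vartheta-\HH\varphi_i,\qquad h:=\vartheta+\HH u=\HH v_i+\theta_i.
\]
Then $\theta_i$ is trace-free, and $\|v_i\|_{L^\infty}+\|\theta_i\|_{C^2}\le c(X,\omega,N)$. We denote by $w_i,m_i$ the functions \eqref{defw} associated with $v_i$, for $x\in\overline B_2$ and $r\le1$.

\begin{proposition}\label{apriori}
Under assumptions \eqref{chi} and \eqref{ass}, the estimate
\begin{equation}\label{main}
w_i(x,r)\le c\,e^{-c\chi(x)}\,r^2\exp\Big(K\int_r^1\sqrt{\mu(\rr)}\,\frac{\dd\rr}\rr\Big)
\end{equation}
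holds in every chart, for $x\in\overline B_2\setminus Z$ and $0<r\le1$. Here $K\equiv K(X,\omega)$ and $c\equiv c(X,\omega,N,\mu)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Three preliminary bounds.} First, let $x\in X$ lie in $\overline B_2$ in the $i$-th chart and in $B_1$ in the $j$-th chart. We claim that
\begin{equation}\label{charts}
\frac{w_i(x,r)}{r^2}\le c_1\frac{w_j(x,\kappa r)}{(\kappa r)^2}\qquad\text{for }\kappa r\le1,\quad c_1\equiv c_1(X,\omega).
\end{equation}
Indeed, let $\rr\le r$. Comparing lengths of curves, we see that the ball of radius $\rr$ about $x$ in the $i$-th chart is contained in the ball of radius $\kappa\rr/2$ about $x$ in the $j$-th chart. The two Lebesgue measures are comparable, and so are the two Euclidean traces of the positive form $\vartheta+\ddb u$. Hence $m_i(x,\rr)\le c_1m_j(x,\kappa\rr)$, and \eqref{charts} follows from the last identity in \eqref{ident}.

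Second, $v_i+c|x|^2$ is bounded and plurisubharmonic for a suitable $c$. Its ball means are convex in $\log r$, and those of $|x|^2$ increase with $r$. Comparing the radii $r$ and $1$, we get
\begin{equation}\label{lelong}
r\partial_rw_i(x,r)\le\frac{c_2}{\log(1/r)}\qquad\text{for }r<1,\quad c_2\equiv c_2(X,\omega,N).
\end{equation}

Third, $\log\det h=F+\log\det g$. By \eqref{ass} and the concavity of $\mu$, there is $c_3\equiv c_3(X,\omega)\ge1$ such that $\sigma(r):=c_3\sqrt{\mu(r)+r}$ satisfies
\begin{equation}\label{oscF}
\log\det h(x)\le(\log\det h)_{B_r(x)}+\sigma(r)^2\qquad\text{if }\kappa r\le e^{N\chi(x)}/N.
\end{equation}

\emph{Step 2: The test function.} We choose, in this order, $\Lambda\ge1$, $\Gamma\ge2N$ and $r_0\in(0,1)$ such that
\begin{equation}\label{choice}
\begin{cases}
\ e^{3\Lambda}>c_1,\qquad\Gamma g/N\ge(\Lambda+2)I\quad\text{on }\overline B_2\text{ in every chart}\\[1mm]
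\ 2c_*\sigma(r_0)\le1,\qquad\sigma(r_0)^2+\dfrac{n(\Gamma+1)c_2}{\log(1/r_0)}\le\sigma_*^2.
\end{cases}
\end{equation}
Let $\phi:=u-\chi+N+1$, so that $\phi\ge1-\chi\ge1$. Define
\[
b_i:=-\Gamma\phi-\log\phi-\Lambda|x|^2,\qquad\psi(r):=-2c_*\int_r^{r_0}\sigma(\rr)\frac{\dd\rr}\rr,
\]
and
\[
\Phi_i(x,r):=\log\frac{w_i(x,r)}{r^2}+\psi(r)+b_i(x),\qquad x\in\overline B_2\setminus Z,\quad0<r\le r_0.
\]
By Lemma \ref{means}, $w_i/r^2$ is smooth and positive up to $r=0$, whereas $\psi'(r)\ge r^{-1/2}$. So $\Phi_i$ increases in $r$ for small $r$, uniformly in $x$. Moreover $\Phi_i\to-\infty$ as $x\to Z$. Therefore the maximum of $\Phi_i(x,r)$ over all $i,x,r$ is attained, say at $(i,x_0,r)$. Set $W:=w_i(x_0,r)/r^2$. It suffices to prove that
\begin{equation}\label{goal}
W\le c\,e^{2N\phi(x_0)}.
\end{equation}
Indeed, $\Gamma\ge2N$ and $\psi\le0$, so \eqref{goal} bounds all the functions $\Phi_j$ from above by a constant. This gives \eqref{main} for radii up to $r_0$. For larger radii \eqref{main} follows from the bound on $v_j$.

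\emph{Step 3: The maximum is a contact point.} If $\kappa r\ge\min\{r_0,e^{N\chi(x_0)}/N\}$, then \eqref{goal} follows from $W\le c/r^2$. We thus assume the opposite inequality, and in particular \eqref{oscF} holds at $(x_0,r)$.

Suppose that $|x_0|=2$, and choose a chart $j$ in which this point lies in $B_1$. Since $\psi$ is increasing, \eqref{charts} and \eqref{choice} give
\[
\Phi_j(x_0,\kappa r)\ge\Phi_i(x_0,r)-\log c_1+3\Lambda>\Phi_i(x_0,r),
\]
which is impossible. So the maximum is interior, and we drop the index $i$.

Let $\eps:=2c_*\sigma(r)\in(0,1]$. As $\sigma$ is increasing, $\psi(\rr)\ge\psi(r)+\eps\log(\rr/r)$. Maximality then gives $w(x,\rr)\le\lambda\rr^{2-\eps}e^{-b(x)}$ with $\lambda:=Wr^\eps e^{b(x_0)}$, and equality holds at $(x_0,r)$. Thus \eqref{touch} is satisfied. Let $A$ be the matrix given by Proposition \ref{key}.

\emph{Step 4: Conclusion.} All functions are now evaluated at $x_0$. By \eqref{chi} we have $\HH\phi\le h-g/N$. Hence, by \eqref{choice},
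\[
-\HH b=\Big(\Gamma+\frac1\phi\Big)\HH\phi-\frac{\partial\phi^*\partial\phi}{\phi^2}+\Lambda I\le(\Gamma+1)h-2I-\frac{\partial\phi^*\partial\phi}{\phi^2}.
\]
Moreover $\partial b^*\partial b\le2(\Gamma+1)^2\partial\phi^*\partial\phi+8\Lambda^2I$. So the last term in \eqref{k2} is at most $c_4r^2(I+\partial\phi^*\partial\phi)$, with $c_4\equiv c_4(X,\omega,N)$. If $W\le c_4\phi^2$, then \eqref{goal} holds. Otherwise that term is absorbed, and \eqref{k2} gives
\begin{equation}\label{Aglob}
A\le h+r^2W\big[(\Gamma+1)h-I\big].
\end{equation}
We combine this with $\log\det A-\log\det h\le\tr(h^{-1}A)-n$ and \eqref{oscF}, and obtain
\begin{equation}\label{final}
\log\det A\le(\log\det h)_{B_r(x_0)}+\sigma(r)^2+r^2W\big[n(\Gamma+1)-\tr h^{-1}\big].
\end{equation}
If $\tr h^{-1}\ge n(\Gamma+1)$, then \eqref{k3} gives $2c_*\sigma(r)=\eps\le c_*\sigma(r)$, which is false. Therefore $\tr h^{-1}<n(\Gamma+1)$, and by \eqref{ass}
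\[
\tr h\le n(\tr h^{-1})^{n-1}\det h\le c\,e^{N\phi}.
\]
On the other hand, \eqref{k1}, \eqref{lelong} and \eqref{choice} give $\sigma(r)^2+n(\Gamma+1)r^2W\le\sigma_*^2\le1$. By \eqref{final} we can apply \eqref{k3} with $\sigma=\sigma_*$. Together with \eqref{Aglob} this yields
\[
W\le8\tr A\le16\tr h\le c\,e^{N\phi}.
\]
This proves \eqref{goal} and the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{t1} completed}
Using a partition of unity and mollification, choose smooth functions $F_j\to F$ uniformly, with the common modulus of continuity $\tilde\mu(\rr):=c(\mu(\rr)+\rr)$. Let $(\mathfrak c_j,u_j)$ be given by (E1). Proposition \ref{apriori} applies to $u_j$, uniformly in $j$, with $\vartheta=\omega$, $Z=\emptyset$, $\chi=0$ and modulus $\tilde\mu$.

\emph{Proof of \eqref{m1}.} Given $\beta\in(0,1)$, we have $K\sqrt{\tilde\mu(\rr)}\le1-\beta$ for small $\rr$. So \eqref{main} gives $w_i(x,r)\le cr^{1+\beta}$. As $\Delta v_i\ge0$, inequality \eqref{lower} yields
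\[
\int_{B_r(x)}|\Delta v_i|\dd y\le cr^{2n-1+\beta}\qquad\text{for }x\in B_2,\ r\le1/4.
\]
By the classical Morrey estimate for the Newtonian potential, $v_i$ is bounded in $C^{1,\beta}(B_{3/2})$. Hence $\|u_j\|_{C^{1,\beta}(X)}\le c$. Along a subsequence, $\mathfrak c_j\to\mathfrak c$ and $u_j\to u_*$ uniformly. By (E4), $u_*$ is a weak solution with datum $F+\mathfrak c$. By (E2), $\mathfrak c=0$ and $u_*=u$. This proves \eqref{m1}.

\emph{Proof of \eqref{m2}.} Now the integral in \eqref{main} stays bounded as $r\to0$. Lemma \ref{means} gives $\omega+\ddb u_j\le c\,\omega$, and the equation then gives $\omega+\ddb u_j\ge\omega/c$. Both inequalities pass to the limit.

\emph{Proof of \eqref{m3}.} Under \eqref{holder} we can take $\mu(\rr)=[F]_{0,\alpha;X}\,\rr^\alpha$, so \eqref{m2} holds. By (E4), Proposition \ref{cond} applies to $u$ in every chart. \qed

\subsection{Proof of Theorem \ref{t2}}
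We first construct $\chi$. The class of $\vartheta$ is big by \cite{DP}. By \cite[Theorem 3.17]{Bou} there is $\chi_1\le0$, smooth off the non-K\"ahler locus, with $\vartheta+\ddb\chi_1\ge\omega/c$. By \cite[Lemma 2.1]{DP} there is $\chi_2$, smooth off $S$, with $\ddb\chi_2\ge-c\,\omega$ and $\chi_2\le\log d$. For small $\delta>0$ and large $N$, the function $\chi:=\chi_1+\delta\chi_2$ satisfies \eqref{chi} with $Z=S$, for each of the K\"ahler forms $\vartheta_j:=\vartheta+\omega/j$. Moreover
\begin{equation}\label{chid}
e^\chi\le d^{\,\delta}.
\end{equation}

Next we approximate $F$. For $j\ge2$ let $\eta_j:=\min\{1,\max\{jd-1,0\}\}$. On $B(x,d(x)/2)$, either $\eta_j\equiv1$, or its Lipschitz constant is at most $j\le4/d(x)$. So $\eta_jF\in C^{0,\alpha}(X)$ satisfies \eqref{poly} with a larger $L$ that is independent of $j$. Choose $F_j\in C^\infty(X)$ with $\|F_j-\eta_jF\|_{C^{0,\alpha/2}}\le1/j$. Then $e^{F_j}\le e(1+e^F)$, and $e^{F_j}\to e^F$ in $L^p$. After adding constants that tend to zero, we have $\int_Xe^{F_j}\omega^n=\int_X\vartheta_j^n$.

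By \cite{Yau} there are smooth solutions to $(\vartheta_j+\ddb u_j)^n=e^{F_j}\omega^n$ with $\vartheta_j+\ddb u_j>0$ and $\sup_Xu_j=0$. Since $\vartheta$ is semipositive with positive volume and the densities are bounded in $L^p$, the $u_j$ are uniformly bounded \cite{EGZ2,DPali}.

We check the remaining conditions in \eqref{ass}, enlarging $N$ independently of $j$. By \eqref{poly} and \eqref{chid} we have $F_j\le N(1-\chi)$. If $\dist(x,y)\le e^{N\chi(x)}/N$, then $\dist(x,y)\le d(x)^{N\delta}/N$. For large $N$ it follows that $y\in B(x,d(x)/2)$ and
\[
|F_j(x)-F_j(y)|\le c\,d(x)^{-c}\dist(x,y)^{\alpha/2}\le c\dist(x,y)^{\alpha/4}.
\]
Thus Proposition \ref{apriori} applies with $\mu(\rr)=c\rr^{\alpha/4}$. Letting $r\to0$ in \eqref{main} gives $\vartheta_j+\ddb u_j\le c\,e^{-c\chi}\omega$ on $X\setminus S$.

A subsequence of $\{u_j\}$ therefore converges in $L^1(X)$, and locally uniformly off $S$, to a bounded $\vartheta$-plurisubharmonic function $u_*$ whose Laplacian is locally bounded off $S$. By (E4), $(\vartheta+\ddb u_*)^n=e^F\omega^n$ on $X\setminus S$, and hence on $X$. By uniqueness, $u_*-u$ is constant. Proposition \ref{cond}, rescaled to small balls in $X\setminus S$, concludes the proof. \qed

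\begin{remark}[Sharpness and limitations]\label{sharp}
On bounded sets, the function $u_0$ in \eqref{example} satisfies $|u_0|\le c|z'|^{2-2/n}$ and $|D^2u_0|\le c|z'|^{-2/n}$. Treating the cases $|z'|\le2|y|$ and $|z'|>2|y|$ separately, we find
\[
|u_0(z+y)+u_0(z-y)-2u_0(z)|\le c|y|^2(|z'|+|y|)^{-2/n}.
\]
Integration in $z'\in\C^{n-1}$ shows that, for each $p\in(n(n-1),\infty]$, condition \eqref{nik} holds with $s=2-2/n+2(n-1)/p$. Since $u_0\notin C^2$, the strict inequality in \eqref{gap} cannot be relaxed. Likewise $u_0\in W^{2,p}_{\r\text{loc}}$ for all $p<n(n-1)$, and $u_0\in C^{1,1-2/n}_{\rm loc}$ (it is Lipschitz when $n=2$), so neither threshold in Corollary \ref{c2} can be lowered. Theorem \ref{t1} shows that such singularities cannot occur on a compact manifold under \eqref{holder}.

Two questions are not addressed here. The square root in the hypothesis of \eqref{m2} comes from \eqref{close}, and we do not know whether the plain Dini condition suffices. We also do not treat estimates up to the boundary for the Dirichlet problem.
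\end{remark}

\end{document}
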